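\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\begin{document}

\title[Global-in-time vortex dynamics]{Global-in-time vortex dynamics for the Gross-Pitaevskii equation}
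\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Helmholtz-Kirchhoff law for Gross-Pitaevskii vortices in the plane holds uniformly on the infinite time interval \([0,\infty)\), along every point vortex motion that breaks up into dipoles with distinct velocities. For each even number of vortices these motions form a non-empty open set. The result covers all well-prepared data satisfying a mild integrability condition, with no symmetry assumption, and so gives the stability of separating vortex dipoles for all time. The main step is a monotonicity formula which says that sound can only push the dipoles apart. Its proof combines averaging in time with a convexity argument for the Airy function of the stress.
\end{abstract}

\maketitle

\section{Introduction}

A two-dimensional superfluid carries two kinds of excitation, quantized vortices and sound. Well-separated vortices move like particles under an explicit system of ODEs. They also exchange energy and momentum with the sound field. The exchange is weak, but it never stops, so it is not clear whether the particle description can survive as \(t\to\infty\).

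We study this question for the Gross-Pitaevskii equation
\begin{equation}\label{GP}
 iu_t+\Delta u+\frac1{\epsilon^2}(1-\abs u^2)u=0,\qquad (x,t)\in\R^2\times\R,
\end{equation}
which conserves the Ginzburg-Landau energy
\[
 E_\epsilon(u)=\int_{\R^2}e_\epsilon(u)\,dx,\qquad e_\epsilon(u)=\frac12\abs{\nabla u}^2+\frac1{4\epsilon^2}(1-\abs u^2)^2 .
\]
Neu \cite{Neu} predicted that, as \(\epsilon\to0\), vortices \(\xi_1,\dots,\xi_n\) of degrees \(d_j=\pm1\) obey the Helmholtz-Kirchhoff system
\begin{equation}\label{HK}
 \dot\xi_j=2\sum_{k\ne j}d_k\frac{(\xi_j-\xi_k)^\perp}{\abs{\xi_j-\xi_k}^2},\qquad (x_1,x_2)^\perp=(-x_2,x_1).
\end{equation}
This law was proved on fixed time intervals by Colliander and Jerrard \cite{CJ}, Lin and Xin \cite{LX} and, in the plane, Bethuel, Jerrard and Smets \cite{BJS}. The quantitative estimates of Jerrard and Spirn \cite{JS08,JS15} reach times of order \(\abs{\log\epsilon}\). Del Pino, Juneman and Musso \cite{dPJM} constructed solutions with a precise expansion on any fixed interval. They identified the first effect of sound on the trajectories, and pointed to the long-time behaviour as the problem in which it should matter. All these arguments use Gr\"onwall's inequality, and their error bounds grow at least exponentially in time.

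In this paper we remove the restriction on time for point vortex motions that break up into dipoles. Informally, we prove the following.
\begin{enumerate}[label=(\roman*)]
\item Along such a motion, the vortices of every well-prepared solution with localized sound follow \eqref{HK} for all \(t\ge0\).
\item The energy transferred to sound over the whole evolution tends to zero with \(\epsilon\).
\item For fixed small \(\epsilon\), the sound leaves the region between the dipoles as \(t\to\infty\), in a time-integrated sense.
\end{enumerate}
To our knowledge, this is the first justification of \eqref{HK} on an infinite time interval for an open set of interacting multi-vortex motions in the plane.

\subsection{Background and statement of the main results}
System \eqref{HK} conserves
\[
 H(\xi)=-\pi\sum_{j\ne k}d_jd_k\log\abs{\xi_j-\xi_k}.
\]
A \emph{dipole} is a pair \(\xi^+,\xi^-\) of degrees \(+1,-1\). On its own, it translates with velocity
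\[
 c(\ell)=-2\ell^\perp/\abs\ell^2,\qquad \ell=\xi^+-\xi^- .
\]
Let \(n=2N\). We call a collisionless solution \(\xi^0:[0,\infty)\to\R^{2n}\) of \eqref{HK} \emph{dispersing} if its vortices can be grouped in dipoles \(\xi_k^{0,\pm}\), \(k=1,\dots,N\), so that as \(t\to\infty\) the distances between different dipoles tend to infinity and
\[
 \ell_k^0(t):=\xi_k^{0,+}(t)-\xi_k^{0,-}(t)\to\ell_k^\infty,
\]
where the vectors \(\ell_k^\infty\) are nonzero and pairwise distinct. In that case
\begin{equation}\label{asym}
 \dot\xi_k^{0,\pm}(t)\to c_k:=c(\ell_k^\infty),\qquad H(\xi^0(t))\equiv2\pi\sum_k\log\abs{\ell_k^\infty},
\end{equation}
and the \(c_k\) are pairwise distinct. Nothing is assumed about the motion before the dipoles separate.

Dispersing solutions form a non-empty open set for every \(N\). Indeed, take distinct nonzero vectors \(\ell_k\) and a large time \(T\), and place dipoles with vectors near \(\ell_k\) at distance \(o(T)\) from \(c(\ell_k)T\). While the dipoles separate linearly, each induces a velocity \(O(t^{-2})\) on the others. Since this is integrable, the separation persists and the dipole vectors converge to nearby limits.

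An explicit example is the head-on collision. It has positive vortices at \(\pm(X,Y)\) and negative ones at \(\pm(X,-Y)\), with \(X^{-2}+Y^{-2}\) constant. Two dipoles arrive along one axis, exchange partners, and leave along the other.

We consider data with \(1-\abs u^2\in L^2\) and \(\nabla u\in H^s\) for all \(s\). They give global smooth solutions of finite energy \cite{Ger,BS}. No estimate below depends on the higher Sobolev norms. The current and the vorticity are
\[
 \jj(u)=\operatorname{Im}(\bar u\nabla u),\qquad Ju=\det\nabla u=\tfrac12\curl\jj(u).
\]
For a disc \(D\), the flat norm \(\norm\lambda_D\) of a measure \(\lambda\) is the supremum of \(\int f\,d\lambda\) over \(1\)-Lipschitz functions \(f\) vanishing outside \(D\). A family \(u_\epsilon^0\), \(\epsilon\to0\), is \emph{well prepared} with respect to \(\xi\) if, for every disc \(D\),
\begin{equation}\label{wp}
 \Big\|Ju_\epsilon^0-\pi\sum_jd_j\delta_{\xi_j}\Big\|_D\to0,\qquad E_\epsilon(u_\epsilon^0)=n(\pi\abs{\log\epsilon}+\gamma_0)+H(\xi)+o(1).
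\end{equation}
Here \(\gamma_0\) is the core energy constant of \cite{BBH}. We also ask that the initial sound be mildly localized:
\begin{equation}\label{loc}
 \sup_\epsilon\Big(\norm{\jj(u_\epsilon^0)}_{L^q}+\epsilon^{-1}\norm{1-\abs{u_\epsilon^0}^2}_{L^q}\Big)<\infty\quad\text{for some }q\in(1,2).
\end{equation}
The product of rescaled radial vortices, which is the first approximation in \cite{dPJM}, satisfies \eqref{wp} and \eqref{loc} when the total degree is zero.

\begin{theorem}\label{thm1}
Let \(\xi^0\) be a dispersing solution of \eqref{HK}. Let \(u_\epsilon\) be solutions of \eqref{GP} whose initial data are well prepared with respect to \(\xi^0(0)\) and satisfy \eqref{loc}. Then there are points \(\xi_j^\epsilon(t)\), \(t\ge0\), such that the following holds as \(\epsilon\to0\).

The vorticity stays concentrated: for every \(R>0\) and every \(i\),
\begin{equation}\label{T1}
 \sup_{t\ge0}\Big\|Ju_\epsilon(t)-\pi\sum_jd_j\delta_{\xi_j^\epsilon(t)}\Big\|_{B(\xi_i^\epsilon(t),R)}\to0 .
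\end{equation}
The vortices follow the Helmholtz-Kirchhoff motion:
\begin{equation}\label{T2}
 \sup_{t\ge0}\frac{\abs{\xi^\epsilon(t)-\xi^0(t)}}{1+t}\to0,\qquad \sup_{t\ge0}\,\abs{\xi_k^{\epsilon,+}(t)-\xi_k^{\epsilon,-}(t)-\ell_k^0(t)}\to0 .
\end{equation}
They account for all of the energy:
\begin{equation}\label{T3}
 \sup_{t\ge0}\,\big|E_\epsilon(u_\epsilon(t))-n(\pi\abs{\log\epsilon}+\gamma_0)-H(\xi^\epsilon(t))\big|\to0 .
\end{equation}
\end{theorem}

The weight \(1+t\) is the natural one, since nearby solutions of \eqref{HK} already drift apart linearly. As the family of data is arbitrary, Theorem \ref{thm1} is a stability statement, and it allows small sound of any frequency. If \(\xi^0\) also disperses as \(t\to-\infty\), like the head-on collision, the symmetry \(u\mapsto\bar u(x,-t)\) gives the conclusions for all \(t\in\R\).

The second result describes the field away from the dipoles. For \(\nu>0\) let
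\[
 \mathcal O_\nu(t)=\{x:\abs{x-c_kt}\ge\nu t\ \text{ for all }k\}.
\]

\begin{theorem}\label{thm2}
Under the assumptions of Theorem \ref{thm1}, for every \(\nu>0\),
\[
 \lim_{T\to\infty}\limsup_{\epsilon\to0}\bigg(\sup_{t\ge T}\int_{\mathcal O_\nu(t)}e_\epsilon(u_\epsilon)\,dx+\int_T^\infty\!\!\int_{\mathcal O_\nu(t)\cap B(0,t/\nu)}e_\epsilon(u_\epsilon)\,dx\,\frac{dt}t\bigg)=0 .
\]
\end{theorem}

In particular, the double integral converges for each fixed small \(\epsilon\).

Some hypothesis on \(\xi^0\) is expected to be necessary. According to Ovchinnikov and Sigal \cite{OS}, a rotating pair of equal vortices radiates and separates like \(t^{1/6}\), whereas \eqref{HK} keeps its size fixed. We do not prove that law. It involves an unbounded amount of radiated energy, and our method needs the energy of the sound to be small. We also do not treat nonzero total degree.

\subsection{Related literature}
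\begin{itemize}[leftmargin=*]
\item Stability for all time is known for a single vortex \cite{GPS} and for energy-minimizing travelling waves \cite{CM}; see also \cite{CP}. These proofs use conservation laws, which do not control the exchange of momentum between several objects.
\item The idea of combining energy conservation with the monotonicity of a localized conserved quantity is due to Martel, Merle and Tsai \cite{MMT}. B\'ethuel, Gravejat and Smets \cite{BGS1d} applied it to chains of dark solitons in one dimension. We follow this scheme. The new difficulty is the monotonicity itself in two dimensions.
\item Small solutions of the planar equation are not known to disperse in general. Dispersive solutions can be constructed from final data \cite{GNT}, but there are also travelling waves of arbitrarily small energy \cite{BGSaut}. Our argument does not use scattering.
\item In three dimensions, Jerrard and Smets \cite{JSm} derived the leapfrogging law for vortex rings and raised the question of estimates valid for all time. Filament motion is studied in \cite{dPJMW}. For the planar Euler equations, global solutions made of two separating vortex pairs were constructed backwards from infinity in \cite{DDMP}.
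\item Our multipliers are of Morawetz type \cite{Mor}, and our treatment of long waves is Lighthill's acoustic analogy \cite{Lig}. Lemma \ref{airy} uses the sup-convolution and the contact set argument of fully nonlinear elliptic theory \cite{CC}. It is close in spirit to Alberti's rank-one theorem \cite{Alb}.
\end{itemize}

\section{Strategy of the proof}

\subsection{Energy and momentum}
The result of \cite{BJS} brings us to a large time \(T_0\) at which the dipoles are far apart. A dipole with vector \(\ell\) has momentum \(P=-2\pi\ell^\perp\). Its energy is \(2\pi\log\abs\ell\) up to a constant, with differential \(\frac12c(\ell)\cdot dP\). If \(\Sigma(t)\ge0\) denotes the energy of the sound, conservation of energy reads at leading order
\[
 \Sigma(t)+\frac12\sum_kc_k\cdot\big(P_k(t)-P_k(T_0)\big)\approx0 .
\]
This does not prevent the dipoles from shrinking while \(\Sigma\) grows. We exclude this by proving that
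\begin{equation}\label{heur}
 \sum_kc_k'\cdot\big(P_k(t)-P_k(T_0)\big)\ge-o(1)\quad\text{for all }t\ge T_0\text{ and all }c_k'\text{ near }c_k .
\end{equation}
Together, the two relations control \(\Sigma\) and each \(P_k\).

\subsection{The pressure of sound}
Away from the dipoles, the sound has a momentum density \(p\) and a symmetric stress \(\cT\), with \(p_t+\dv\cT=0\). We test this law with a monotone vector field that equals \(c_k'\) near the \(k\)th dipole. Such a field exists because the dipoles recede from one another. Inequality \eqref{heur} then follows if \(\cT\) is nonnegative on average.

For linear waves this is a consequence of the equipartition of energy. The cubic terms can be absorbed where the multiplier is strictly monotone. A bounded multiplier must degenerate at infinity, however, and we have to let it do so in the region where sound travels. There the cubic terms give an error of order \(1/t\), which is not integrable. They need not decay, because of the small travelling waves.

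We therefore integrate the stress in time. The result is an almost divergence-free matrix field on the plane, that is, the cofactor matrix of the Hessian of an Airy function. Its trace is essentially nonnegative. The cubic terms matter only near the tracks of concentrated waves, and these tracks cover a small area. We show that a subharmonic function whose Hessian is nonnegative outside a set of small area is close to a convex function. This improves the error by a power of \(t\).

\subsection{Outline of the paper}
Section \ref{sec:airy} contains the lemma on matrix fields. Section \ref{sec:sound} derives the local identities for sound, and Section \ref{sec:pos} proves the positivity of the averaged stress. The monotonicity formula is established in Section \ref{sec:mono}. Section \ref{sec:stat} gives the energy estimate near the dipoles, and Section \ref{sec:end} completes the proofs.

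Throughout, \(K\ge0\) is a smooth radial function supported in \(B_1\) with \(\int K=1\), and \(K_L=L^{-2}K(\cdot/L)\). We fix a smooth nonincreasing \(\chi\) with \(\chi=1\) on \([0,1]\) and \(\chi=0\) on \([2,\infty)\). Inequalities between symmetric matrices are meant in the sense of quadratic forms.

\section{A lemma on divergence-free matrix fields}\label{sec:airy}

\begin{lemma}\label{airy}
Let \(M\) be a smooth field of symmetric \(2\times2\) matrices on \(\overline{B_3}\). Let \(0<\vartheta<1\), and let \(\cD\subset B_3\) have measure at most \(\vartheta^4\). Suppose that, for some integrable \(h\ge0\),
\[
 \tr M\ge-h\ \text{ and }\ \abs{\dv M}\le h\ \text{ in }B_3,\qquad M\ge-hI\ \text{ in }B_3\setminus\cD .
\]
Then, with an absolute constant \(C\),
\[
 \int KM\,dx\ge-C\Big(\vartheta\int_{B_3}\abs M+\vartheta^{-4}\int_{B_3}h\Big)I .
\]
\end{lemma}

\begin{proof}
The claim is trivial unless \(\vartheta\) is small. By homogeneity we may assume \(\int\abs M\le1\) and \(\int h\le\vartheta^5\). We must show that \(\int KM\ge-C\vartheta I\).

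\textbf{Step 1: A subharmonic potential.} On traceless symmetric fields, the divergence is a Cauchy-Riemann operator. Convolving a cut-off of \(\dv M\) with its fundamental solution, we obtain a smooth traceless symmetric field \(M_0\) with \(\dv M_0=\dv M\) in \(B_{5/2}\) and \(\norm{M_0}_{L^1(B_3)}\le C\vartheta^5\). Hence, in \(B_{5/2}\),
\[
 M-M_0=\begin{pmatrix}\partial_{22}\Phi_0&-\partial_{12}\Phi_0\\-\partial_{12}\Phi_0&\partial_{11}\Phi_0\end{pmatrix}
\]
for a smooth function \(\Phi_0\). After subtracting an affine function, \(\norm{\Phi_0}_{W^{2,1}}\le C\). The matrices \(M-M_0\) and \(\nabla^2\Phi_0\) are conjugate by a rotation of angle \(\pi/2\).

Let \(\Phi_1\) be the Newtonian potential of a cut-off of the Lipschitz function \((\tr M)^-\), so that \(\Delta\Phi_1=(\tr M)^-\) in \(B_{5/2}\). Then \(\Phi_1\in C^2\) and \(\norm{\Phi_1}_{W^{1,1}(B_3)}\le C\vartheta^5\). The weak \((1,1)\) Calder\'on-Zygmund estimate gives \(\abs{\{\abs{\nabla^2\Phi_1}>\vartheta\}}\le C\vartheta^4\).

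The function \(\Phi=\Phi_0+\Phi_1\) is subharmonic in \(B_{5/2}\), with \(\norm\Phi_{W^{1,1}}\le C\). In particular \(\norm\Phi_{L^2}\le C\), and \(\Phi\le C\) on \(\overline{B_2}\). By Chebyshev's inequality,
\begin{equation}\label{bad}
 \nabla^2\Phi\ge-C\vartheta I\quad\text{outside a set }\mathcal B\text{ with }\abs{\mathcal B}\le C\vartheta^4 .
\end{equation}

\textbf{Step 2: Sup-convolution.} Put \(\Lambda=\vartheta^{-3}\) and
\[
 \Psi(x)=\max_{\abs y\le2}\Big(\Phi(y)-\frac\Lambda2\abs{x-y}^2\Big),\qquad x\in B_{3/2}.
\]
Averaging over \(y\in B(x,\vartheta)\) and using the \(L^2\) bound gives \(\Psi(x)\ge-C/\vartheta\). So every maximizer satisfies \(\abs{y-x}\le r:=C\vartheta\), and is an interior point.

Let \(\Phi_r(x)\) be the mean of \(\Phi\) over \(B(x,r)\). By subharmonicity,
\[
 \Phi(x)\le\Psi(x)\le\sup_{B(x,r)}\Phi_r\le\Phi_r(x)+\frac Cr\int_{B(x,2r)}\abs{\nabla\Phi}.
\]
Integration gives \(\norm{\Psi-\Phi}_{L^1(B_1)}\le C\vartheta\).

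\textbf{Step 3: The Hessian of \(\Psi\).} The function \(\Psi+\frac\Lambda2\abs x^2\) is convex. Thus \(\Psi\) is twice differentiable almost everywhere, and its distributional Hessian dominates the pointwise one, which is at least \(-\Lambda I\). Let \(x\) be a point of twice differentiability and \(y\) a maximizer. For small \(v\) we have \(\Psi(x+v)-\Psi(x)\ge\Phi(y+v)-\Phi(y)\), so \(\nabla^2\Psi(x)\ge\nabla^2\Phi(y)\). Moreover
\[
 x=X(y):=y-\Lambda^{-1}\nabla\Phi(y),\qquad \nabla X(y)\ge0,\qquad\tr\nabla X(y)\le2 .
\]
Hence \(0\le\det\nabla X(y)\le1\). By the area formula, the points \(x\) with a maximizer in \(\mathcal B\) form a set of measure at most \(\abs{\mathcal B}\). With \eqref{bad}, this gives
\[
 \int K\,\nabla^2\Psi\ge-C(\vartheta+\Lambda\vartheta^4)I\ge-C\vartheta I .
\]
Finally, integrate by parts twice and use \(\norm{\Psi-\Phi_0}_{L^1(B_1)}\le C\vartheta\). We obtain \(\int K\nabla^2\Phi_0\ge-C\vartheta I\), and the lemma follows.
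\end{proof}

\section{The momentum and stress of sound}\label{sec:sound}

In Sections \ref{sec:sound}--\ref{sec:mono} we work at the scale of the cores. Thus \(u\) is a smooth finite-energy solution of \(iu_t+\Delta u+(1-\abs u^2)u=0\), and \(e=e_1(u)\). We set
\[
 \eta=\abs u^2-1,\qquad Q=2\operatorname{Re}(\nabla u\otimes\nabla\bar u).
\]
Then \(Q\ge0\) and \(\tr Q=2\abs{\nabla u}^2\). The conservation laws of mass and momentum are
\begin{equation}\label{cons}
 \eta_t+2\dv\jj=0,\qquad\jj_t+\dv Q+\nabla\big(\eta+\tfrac12\eta^2-\tfrac12\Delta\eta\big)=0 .
\end{equation}

\subsection{A regularized phase}
Small energy does not prevent \(u\) from vanishing, so we use the phase of \(m=K*u\). Let \(\delta_0>0\) be a small absolute constant, which will be decreased finitely many times. We call \((x,t)\) \emph{regular} if
\[
 \se(x,t):=\int_{B(x,4)}e(y,t)\,dy\le\delta_0 .
\]
Near a regular point, let \(\varphi\) be a branch of \(\arg m\), and write
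\[
 u=e^{i\varphi}(1+\omega),\qquad\omega=\alpha+i\beta,\qquad\psi=\varphi+\beta,\qquad\sa(x,t)=\norm{\omega(t)}_{L^2(B(x,1))} .
\]
Then \(\eta=2\alpha+\abs\omega^2\). With \(V=\varphi_t+\abs{\nabla\varphi}^2+\eta\), the equation becomes
\begin{equation}\label{omega}
 \omega_t=i\Delta\omega-2\nabla\varphi\cdot\nabla\omega-(\Delta\varphi+iV)(1+\omega).
\end{equation}

\begin{lemma}\label{local}
If \((x,t)\) is regular, then \(\abs m\ge\frac12\) on \(B(x,3)\), and
\begin{equation}\label{locb}
 \norm\omega_{H^1(B(x,2))}+\sup_{B(x,2)}\big(\abs{\nabla m}+\abs{\nabla\varphi}+\abs{\nabla^2\varphi}+\abs{\varphi_t}\big)\le C\se^{1/2}.
\end{equation}
At such a point,
\begin{equation}\label{phij}
 \nabla\varphi=K*\jj+O(\se),\qquad\varphi_t=-K*\eta+\Delta\log\abs m+O(\se).
\end{equation}
If \((x,s)\) is regular for all \(\abs{s-t}\le1\), then
\begin{equation}\label{amp}
 \sa(x,t)^2\le C\int_{t-1}^{t+1}\se(x,s)\,ds .
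\end{equation}
\end{lemma}

\begin{proof}
By the Poincar\'e-Sobolev inequality, \(u\) is within \(C_p\se^{1/2}\) of its mean in \(L^p(B(x,4))\) for each \(p<\infty\). Since \(\abs{\abs u-1}\le\abs\eta\), the mean has modulus \(1+O(\se^{1/2})\). These facts and the identity \(m_t=i\Delta m-iK*(\eta u)\) give the lower bound on \(\abs m\) and \eqref{locb}.

Next, replacing \(u(y)\) by \(m(x)\) inside the convolutions gives
\[
 K*\jj=\operatorname{Im}(\bar m\nabla m)+O(\se),\qquad K*(\eta u)=m\,K*\eta+O(\se).
\]
Now \eqref{phij} follows from \(\nabla\varphi=\operatorname{Im}(\nabla m/m)\), \(\varphi_t=\operatorname{Im}(m_t/m)\) and
\[
 \Delta m/m=\dv(\nabla m/m)+(\nabla m/m)^2 .
\]

Finally, let \(f(s)=\int\chi(\abs{y-x})\abs{\omega(y,s)}^2dy\). By \eqref{omega}, one integration by parts and \eqref{locb}, we have \(f+\abs{f'}\le C\se(x,s)\). This implies \eqref{amp}.
\end{proof}

We call a density \(X\) \emph{quadratic} if \(\int_{B(x,1)}\abs X\le C\se(x)\) at regular points, and \emph{cubic} if \(\int_{B(x,1)}\abs X\le C\sa(x)\se(x)\). The symbol \(\cC\) stands for any cubic density. By \eqref{locb}, products of the following two types are cubic:
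\begin{itemize}
\item \(\omega\,\nabla\omega\,\nabla\varphi\);
\item \(\omega\) times two or more factors among \(\omega,\nabla\varphi,\Delta\varphi,\varphi_t\).
\end{itemize}
Here \(\omega\) denotes either of its components. All the terms called \(\cC\) below are sums of such products. Note that \(\sa\le C\delta_0^{1/2}\).

Let \(g\ge0\) be Lipschitz, and suppose the energy in the \(5\)-neighbourhood \(\mathcal N\) of its support is at most \(\delta_0\). Averaging over unit discs gives
\begin{equation}\label{weight}
 \int g\abs X\le C\int ge+C\norm{\nabla g}_\infty\int_{\mathcal N}e\qquad\text{for quadratic }X .
\end{equation}
For cubic \(X\), the right-hand side may be multiplied by the supremum of \(\sa\) over the \(1\)-neighbourhood of the support.

\subsection{The momentum law}
Define
\[
 \Gamma=\psi-\alpha\beta,\qquad p=\jj-\nabla\Gamma,\qquad\cT=Q+\big(\eta+\tfrac12\eta^2-\tfrac12\Delta\eta+\Gamma_t\big)I,
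\]
and let \(\cL=\abs{\nabla\psi}^2-\abs{\nabla\alpha}^2-2\alpha^2\). By \eqref{cons},
\begin{equation}\label{plaw}
 p_t+\dv\cT=0 .
\end{equation}

\begin{lemma}\label{stress}
At regular points the density \(p\) is quadratic, and
\begin{equation}\label{Tform}
 \cT=Q-\big(\cL+\Delta(\alpha^2)+\cC\big)I,\qquad e\le\abs{\nabla u}^2-\tfrac12\cL+\cC .
\end{equation}
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{j2}
 \jj=\nabla\psi+\jj_2,\qquad\jj_2=\eta\nabla\varphi+\alpha\nabla\beta-\beta\nabla\alpha .
\end{equation}
So \(p=\eta\nabla\varphi+2\alpha\nabla\beta\), and both \(\jj_2\) and \(p\) are quadratic. The real and imaginary parts of \eqref{omega} give
\begin{align}
 \psi_t&=\Delta\alpha-\eta-2\nabla\varphi\cdot\nabla\beta-\beta\Delta\varphi-\abs{\nabla\varphi}^2-\alpha(\varphi_t+\eta)+\cC,\notag\\
 (\alpha\beta)_t&=-\beta\Delta\psi+\alpha\Delta\alpha-\alpha(\varphi_t+\eta)+\cC.\label{ab}
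\end{align}
Subtracting, we find
\[
 \Gamma_t=\Delta\big(\alpha+\tfrac12\beta^2-\tfrac12\alpha^2\big)-\eta-\abs{\nabla\psi}^2+\abs{\nabla\alpha}^2+\cC .
\]
Since \(\frac12\eta^2=2\alpha^2+\cC\), this yields the formula for \(\cT\). Finally \(\nabla u=e^{i\varphi}(\nabla\alpha+i\nabla\psi+i\omega\nabla\varphi)\). Hence \(\abs{\nabla u}^2=\abs{\nabla\alpha}^2+\abs{\nabla\psi}^2+\cC\), and \(e=\abs{\nabla\psi}^2-\frac12\cL+\cC\).
\end{proof}

The densities \(Q\), \(\cL\) and \(\nabla(\alpha^2)\) are quadratic. Therefore
\begin{equation}\label{crude}
 \Big|\int\mathsf B:\cT\,dx\Big|\le C\big(\norm{\mathsf B}_\infty+\norm{\nabla\mathsf B}_\infty\big)
\end{equation}
whenever the energy in the \(5\)-neighbourhood of the support of \(\mathsf B\) is at most \(\delta_0\).

\subsection{Equipartition}
The term \(\cL\) is negligible on average, except for the contribution of long waves. We measure these by
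\[
 \cW(L,t)=\norm{K_L*\eta(t)}_{L^2(\R^2)}+\norm{K_L*\jj(t)}_{L^2(\R^2)}+L^{-1}.
\]

\begin{lemma}\label{equi}
Let \(L\ge1\), and let \(U=U(t)\) be a set whose \((L+10)\)-neighbourhood carries energy at most \(\delta_0\). On \(U\), each of \(\cL\) and \(\cL+\Delta(\alpha^2)\) has the form
\[
 \partial_tF_0+\dv F+G+\cC,
\]
where \(\norm{F_0}_{L^1(U)}+\norm F_{L^1(U)}\le CL\) and \(\norm G_{L^1(U)}\le C\cW(L,t)\).
\end{lemma}

\begin{proof}
Put \(\bar\varphi=K_L*\varphi\) and \(\tilde\varphi=\varphi-\bar\varphi\), using a branch of \(\varphi\) on the disc of convolution. By \eqref{cons},
\[
 \partial_t(\tfrac12\eta\tilde\varphi)=-\tilde\varphi\dv\jj+\alpha\varphi_t-\tfrac12\eta\bar\varphi_t+\cC .
\]
Add this to \eqref{ab}, and use \(\jj\cdot\nabla\varphi=\nabla\psi\cdot\nabla\varphi+\cC\). We obtain the stated form for \(\cL\), with
\[
 F_0=\alpha\beta+\tfrac12\eta\tilde\varphi,\qquad F=\beta\nabla\psi-\alpha\nabla\alpha+\tilde\varphi\,\jj,\qquad G=\jj\cdot\nabla\bar\varphi+\tfrac12\eta\bar\varphi_t .
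\]
For \(\cL+\Delta(\alpha^2)\), add \(\nabla(\alpha^2)\) to \(F\).

On \(U\), the functions \(\eta\) and \(\nabla\psi\) are bounded in \(L^2\), and \(\jj_2\) is bounded in \(L^1\). By \eqref{locb}, \(\norm{\tilde\varphi}_{L^2}+\norm{\tilde\varphi}_{L^\infty}\le CL\) and \(\norm{\nabla\bar\varphi}_{L^\infty}\le C/L\). Convolve \eqref{phij} with \(K_L\), and use \(\norm{K_L}_{L^2}+\norm{\nabla K_L}_{L^1}\le C/L\). This gives
\[
 \norm{\nabla\bar\varphi}_{L^2(U)}+\norm{\bar\varphi_t}_{L^2(U)}\le C\cW(L,t).
\]
The bounds now follow from \eqref{j2} and H\"older's inequality.
\end{proof}

\section{Positivity of the averaged stress}\label{sec:pos}

Let \(\nn=x^\perp/\abs x\). The next result improves the lower bound \(-C\) given by \eqref{crude}.

\begin{proposition}\label{pos}
Let \(\sigma\in(0,1)\), let \(T\) be large depending on \(\sigma\), and let \(\mathcal I\subset[T,2T]\) be an interval. Suppose that
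\[
 \int_{\abs x\ge\sigma T/4}e(x,t)\,dx\le\delta_0\qquad\text{for }t\in\mathcal I .
\]
Let \(b\ge0\) be smooth on \(\R^2\times\mathcal I\), vanish for \(\abs x\le\sigma T\), and satisfy \(b+T\abs{\nabla_{x,t}b}\le1\). Then
\[
 \frac1T\int_{\mathcal I}\!\int b\;\nn\cdot\cT\nn\,dx\,dt\ge-C_\sigma\vartheta,\qquad\vartheta:=\Big(T^{-0.01}+\sup_{t\in\mathcal I}\cW(T^{0.45},t)\Big)^{1/5}.
\]
\end{proposition}

\begin{proof}
By \eqref{crude} we may assume \(\vartheta<1\). We use the three scales
\[
 L'=T^{0.45},\qquad L=T^{0.46},\qquad\lambda=T^{0.98}.
\]

\textbf{Step 1: Averaging.} Multiply \(b\) by a cut-off in time, so that it vanishes within distance \(T^{0.99}\) of the ends of \(\mathcal I\), and \(\abs{b_t}\le CT^{-0.99}\). By \eqref{crude} this changes the left-hand side by \(O(T^{-0.01})\). Replacing \(b\,\nn\otimes\nn\) by its convolution with \(K_\lambda*K_L\) changes it by \(O(\lambda/T)\). It therefore suffices to prove
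\begin{equation}\label{goal}
 \int_{\abs{x_0}\ge\sigma T}\nn(x_0)\cdot(K_\lambda*M_{x_0})(x_0)\,\nn(x_0)\,dx_0\ge-CT\vartheta,
\end{equation}
where
\[
 M_{x_0}(x)=\int_{\mathcal I}b(x_0,t)\,(K_L*\cT)(x,t)\,dt .
\]

\textbf{Step 2: The tracks of concentrated waves.} Let \(U=\{\abs x\ge\sigma T/2\}\). Let \(\mathcal H\) be the set of \(x\in U\) such that \(\sa(x,t)>T^{-0.01}\) at some time \(t\in\mathcal I\) at distance at least \(1\) from the ends of \(\mathcal I\). By \eqref{amp},
\[
 \int_{\mathcal I}\int_{B(x,4)}e\ge C^{-1}T^{-0.02}\qquad\text{for }x\in\mathcal H .
\]
So an \(8\)-separated subset of \(\mathcal H\) has at most \(CT^{1.02}\) points. The \(2L\)-neighbourhood \(\cD\) of \(\mathcal H\) therefore satisfies
\begin{equation}\label{dirty}
 \abs\cD\le CT^{1.02}L^2=CT^{-0.02}\lambda^2\le\vartheta^4\lambda^2 .
\end{equation}

\textbf{Step 3: Pointwise bounds.} Apply Lemma \ref{equi} on \(U\) at scale \(L'\). For \(\abs x\ge3\sigma T/4\), set
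\begin{align*}
 \mu(x)&=L^{-2}\int_{\mathcal I}\int_{B(x,2L)}e,\\
 h(x)&=T^{-0.01}\mu(x)+\int_{\mathcal I}\Big(T^{-0.99}K_L*\abs{F_0}+\abs{\nabla K_L}*\abs F+K_L*\abs G\Big)dt,
\end{align*}
where the terms from both decompositions in that lemma are included. These functions do not depend on \(x_0\). Since \(L'/L=T^{-0.01}\),
\begin{equation}\label{muh}
 \int\mu\le CT,\qquad\int h\le CT\vartheta^5 .
\end{equation}

Fix \(x_0\), and write \(M=M_{x_0}\) and \(\langle X\rangle=\int_{\mathcal I}b(x_0,t)K_L*X\,dt\). Use \eqref{Tform} and Lemma \ref{equi}, and integrate by parts. This gives
\begin{equation}\label{Mform}
 \abs{M-\langle Q\rangle}\le C\langle\abs\cC\rangle+Ch,\qquad\langle e\rangle\le\langle\abs{\nabla u}^2\rangle+C\langle\abs\cC\rangle+Ch .
\end{equation}
By \eqref{weight} with \(g=K_L(x-\cdot)\),
\[
 \langle\abs\cC\rangle\le C\delta_0^{1/2}\langle e\rangle+Ch\ \text{ everywhere},\qquad\langle\abs\cC\rangle\le CT^{-0.01}\mu\ \text{ outside }\cD .
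\]
For small \(\delta_0\), the first bound and \eqref{Mform} give \(\langle e\rangle\le2\langle\abs{\nabla u}^2\rangle+Ch\). Since \(\tr Q=2\abs{\nabla u}^2\) and \(Q\ge0\), we conclude that
\[
 \tr M\ge-Ch\ \text{ everywhere},\qquad M\ge-ChI\ \text{ outside }\cD .
\]
Also \(\abs M\le C\mu\). By \eqref{plaw}, \(\dv M=\int b_t(x_0,t)K_L*p\,dt\), so
\[
 \lambda\abs{\dv M}\le CT^{-0.01}\mu\le Ch .
\]

\textbf{Step 4: Conclusion.} In view of \eqref{dirty}, Lemma \ref{airy} applies to \(y\mapsto M(x_0+\lambda y)\). It gives
\[
 (K_\lambda*M_{x_0})(x_0)\ge-\frac C{\lambda^2}\Big(\int_{B(x_0,3\lambda)}\vartheta\mu+\vartheta^{-4}h\Big)I .
\]
Integrating in \(x_0\) and using \eqref{muh}, we obtain \eqref{goal}.
\end{proof}

\section{The monotonicity formula}\label{sec:mono}

We keep the scale of the cores, and \(\epsilon\) is now only a parameter. The dipoles have size of order \(\epsilon^{-1}\) and velocities close to \(\epsilon c_k\). Fix distinct vectors \(c_k\), numbers \(q\in(1,2)\) and \(C_0\ge1\), and \(\nu>0\) so small that
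\[
 4\nu\le\abs{c_k-c_l}\quad(k\ne l),\qquad\abs{c_k}+2\nu\le1/\nu .
\]
Put \(\kappa=\nu/(8\norm{\chi'}_\infty)\le\nu/8\). We make the following assumptions on an interval \([t_0,t_1]\) with \(t_0=T_0\epsilon^{-2}\).
\begin{enumerate}[label=(H\arabic*)]
\item \(E_1(u)\le C_0\abs{\log\epsilon}\) and \(\norm{\eta(0)}_{L^q}+\norm{\jj(0)}_{L^q}\le C_0\epsilon^{1-2/q}\).
\item There are Lipschitz curves \(z_k\) with \(\abs{z_k(t)-\epsilon c_kt}\le\kappa\epsilon t\) and \(\abs{\dot z_k}\le C_0\epsilon\).
\item The energy outside the discs \(B(z_k(t),R/\epsilon)\) is at most \(\delta_0\).
\item \(\norm{Ju(t)}_{B(z_k(t),8R/\epsilon)}\le C_0/\epsilon\) for each \(k\).
\end{enumerate}
Let \(\chi_k=\chi(\epsilon\abs{x-z_k}/4R)\). The momentum of the \(k\)th dipole is
\[
 P_k(t)=-2\int\chi_k\,(x-z_k)^\perp Ju\,dx .
\]

\begin{proposition}\label{mono}
Assume \textup{(H1)--(H4)}, where \(R\ge R_0(C_0)\), \(T_0\) is large depending on \(R\), and \(\epsilon\) is small. Then, whenever \(\abs{c_k'-c_k}\le\kappa\) for all \(k\),
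\[
 \epsilon\sum_kc_k'\cdot\big(P_k(t_1)-P_k(t_0)\big)\ge\frac12\int_{t_0}^{t_1}\!\!\int_{\mathcal G(t)}e\,dx\,\frac{dt}t-C\big(T_0^{-\gamma}+\epsilon^{1/2}\abs{\log\epsilon}\big),
\]
where
\[
 \mathcal G(t)=\{\abs x\le\epsilon t/\nu,\ \abs{x-\epsilon c_kt}\ge\nu\epsilon t\text{ for all }k\}.
\]
The constants \(C,\gamma>0\) do not depend on \(\epsilon\), \(T_0\) or \(t_1\).
\end{proposition}

\subsection{A global momentum density}
For large \(T_0\), the discs \(B(z_k,8R/\epsilon)\) are disjoint, and all points outside the discs \(B(z_k,2R/\epsilon)\) are regular. Let \(D_k\) be the degree of \(m\) around the \(k\)th disc. Then
\[
 2\int\chi_kJu=-\int\nabla^\perp\chi_k\cdot(\nabla\Gamma+p)=2\pi D_k+O(\epsilon).
\]
By (H4), the left-hand side is \(O(C_0/R)\). Hence \(D_k=0\), and \(\varphi\) has a single-valued branch outside the discs \(B(z_k,2R/\epsilon)\), continuous in time. Set
\[
 \tilde\Gamma=\Big(1-\sum_k\chi(\epsilon\abs{x-z_k}/2R)\Big)\Gamma,\qquad\tilde p=\jj-\nabla\tilde\Gamma,
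\]
and define \(\tilde\cT\) like \(\cT\), with \(\tilde\Gamma\) in place of \(\Gamma\). Then \(\tilde p_t+\dv\tilde\cT=0\) and \(\curl\tilde p=2Ju\) in the whole plane. Outside the discs \(B(z_k,4R/\epsilon)\), we have \((\tilde p,\tilde\cT)=(p,\cT)\), and \(p\) is bounded in \(L^1\) there.

Since \(\curl(\chi_k\tilde p)=2\chi_kJu+\nabla^\perp\chi_k\cdot p\), every Lipschitz \(f\) with \(f(z_k)=0\) satisfies
\begin{equation}\label{pJ}
 \int\chi_k\,\tilde p\cdot\nabla^\perp f=-2\int\chi_kf\,Ju+O(\norm{\nabla f}_\infty).
\end{equation}
Taking \(f\) affine gives
\begin{equation}\label{pP}
 \int\chi_k\tilde p=P_k+O(1).
\end{equation}

\subsection{Long waves}
\begin{lemma}\label{low}
For \(t\in[t_0,t_1]\) and \(L\ge1/\epsilon\),
\[
 \cW(L,t)\le C\big((\epsilon L)^{1-2/q}+\abs{\log\epsilon}\,t^{3/4}L^{-7/4}\big).
\]
\end{lemma}

\begin{proof}
We first bound the divergence-free part of \(K_L*\jj\), by duality. Let \(f=K_L*g\), where \(g\in C_c^\infty\) and \(\norm{\nabla g}_{L^2}\le1\). Then \(\norm{\nabla f}_\infty\le C/L\). By \eqref{pJ} applied to \(f-f(z_k)\), and by (H4),
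\[
 \Big|\int\jj\cdot\nabla^\perp f\Big|=\Big|\int\tilde p\cdot\nabla^\perp f\Big|\le\frac C{\epsilon L}\le C(\epsilon L)^{1-2/q}.
\]

The density and the gradient part of \(\jj\) are controlled by
\[
 Z=(1-\tfrac12\Delta)^{1/2}\eta+i\sqrt2\,\abs D^{-1}\dv\jj,\qquad\abs D=(-\Delta)^{1/2}.
\]
Put \(\Omega(s)=s\sqrt{2+s^2}\) and \(\mathsf N=Q+\frac12\eta^2I\). Then \eqref{cons} becomes
\[
 Z_t=i\Omega(\abs D)Z-i\sqrt2\,\abs D^{-1}\dv\dv\mathsf N .
\]
By (H1), \(\norm{\mathsf N}_{L^1}\le C\abs{\log\epsilon}\). By (H1) and Young's inequality, \(\norm{K_L*Z(0)}_{L^2}\le C(\epsilon L)^{1-2/q}\).

The squared \(L^2\) norm of the Duhamel term in \(K_L*Z(t)\) is at most
\[
 C\abs{\log\epsilon}^2\int_0^t\!\!\int_0^t\sup\abs{\mathcal K(x,s-s')}\,ds\,ds' .
\]
Here the supremum is over \(x\) and over the kernels
\[
 \mathcal K(x,s)=\int e^{i(x\cdot\zeta-s\Omega(\abs\zeta))}\,\frac{\zeta_a\zeta_b\zeta_c\zeta_d}{\abs\zeta^2}\,\abs{\widehat K(L\zeta)}^2\,d\zeta .
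\]
We claim that \(\abs{\mathcal K}\le CL^{-7/2}\abs s^{-1/2}\). If \(\abs x\ge\abs s\), stationary phase in the angle gives a factor \((\abs x\abs\zeta)^{-1/2}\), and the claim follows. If \(\abs x<\abs s\), the radial derivative of the phase is monotone and at least \((\sqrt2-1)\abs s\) in modulus. The first derivative test then gives \(\abs{\mathcal K}\le CL^{-3}\abs s^{-1}\), and we take the geometric mean with the trivial bound \(CL^{-4}\).

The Duhamel term is therefore at most \(C\abs{\log\epsilon}\,t^{3/4}L^{-7/4}\) in \(L^2\).
\end{proof}

\subsection{The multiplier}
We construct a vector field \(A(x,t)\) and a weight \(w\ge0\). Let \(\sigma\) be a small absolute constant, fixed below, and write \(\tau=\epsilon^2t\ge T_0\).

\textit{Away from the dipoles.} Let \(g\) be smooth and nonincreasing, with \(g=1\) on \([0,1]\) and \(g(s)=s^{-1/2}\) for \(s\ge2\). With \(r=\abs x/t\) and \(\hat x=x/\abs x\), set
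\[
 f(r)=\int_0^r\chi(s/\sigma)\,g(\nu s/\epsilon)\,ds,\qquad A=f(r)\,\hat x,\qquad w=f'(r)/t .
\]
Then \(A=x/t\) for \(r\le\epsilon/\nu\), and \(f\le C\epsilon^{1/2}\). For \(r\le2\sigma\), the ratio \(f(r)/(r\,g(\nu r/\epsilon))\) lies between \(\frac12\) and an absolute constant. We split \(\nabla A=\mathsf A_1+\mathsf A_2\), where
\[
 \mathsf A_1=w\,\hat x\otimes\hat x+\chi(r/\sigma)\frac{f(r)}{\abs x}\,\nn\otimes\nn,\qquad\mathsf A_2=\big(1-\chi(r/\sigma)\big)\frac{f(r)}{\abs x}\,\nn\otimes\nn .
\]
Note that \(\abs{A_t}=r\,w\le2\sigma w\).

\textit{Near the dipoles.} Put \(y=(x-z_k)/(\epsilon t)\). The discs \(\abs y\le\nu\) are disjoint and lie in the region where \(A=x/t\). We redefine \(A\) and \(w\) on them. Let \(\zeta\) be smooth and nondecreasing, with \(\zeta(s)=s^2\) near \(0\) and \(\zeta=1\) for \(s\ge\frac12\). Set
\begin{gather*}
 \zeta_1=\zeta(\abs y/\nu)\big(1-\chi(\tau^{1/4}\abs y)\big),\qquad\zeta_2=1-\chi(2\abs y/\nu),\qquad\mathbf g_k=\frac{z_k}{\epsilon t}-c_k',\\
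 A=\epsilon\big(c_k'+\zeta_1y+\zeta_2\mathbf g_k\big),\qquad w=\zeta_1/t .
\end{gather*}
The two definitions match at \(\abs y=\nu\). On these discs, let \(\mathsf A_1\) be the symmetric part of
\[
 \nabla A=t^{-1}\big(\zeta_1I+y\otimes\nabla_y\zeta_1+\mathbf g_k\otimes\nabla_y\zeta_2\big),
\]
and let \(\mathsf A_2=0\). The second term is nonnegative, since \(\zeta_1\) is radial and nondecreasing. The third is supported where \(\zeta_1=1\). As \(\abs{\mathbf g_k}\le2\kappa\), it has norm at most \(1/(2t)\).

Direct differentiation, using \(\abs{\partial_ty}\le C/t\), gives the following properties for small \(\epsilon\) and large \(T_0\). The constant \(C_1\) is absolute.
\begin{enumerate}[label=(A\arabic*)]
\item \(\abs A\le C\epsilon^{1/2}\). For \(\abs{x-z_k}\le\tau^{3/4}/\epsilon\), we have \(A=\epsilon c_k'\) and \(w=0\).
\item \(\mathsf A_1\ge\frac12wI\) and \(w\le1/t\), with \(w=1/t\) on \(\mathcal G(t)\).
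\item \(\abs{\mathsf A_1}\le C_1w+Ct^{-1}\tau^{-1/2}\) and \(\abs{A_t}\le2\sigma w+Ct^{-1}\tau^{-1/2}\).
\item \(\abs{\nabla_{x,t}\mathsf A_1}+\abs{\nabla_{x,t}w}\le C\epsilon^{-1}t^{-2}\).
\item For \(t\in[T,2T]\), \(\mathsf A_2=C\epsilon^{1/2}T^{-1}b\,\nn\otimes\nn\), with \(b\) as in Proposition \ref{pos}.
\end{enumerate}
The terms \(t^{-1}\tau^{-1/2}\) in (A3) come from the region \(\abs y\le2\tau^{-1/4}\).

\subsection{Proof of Proposition \ref{mono}}
By (A1), the derivatives of \(A\) are supported where \((\tilde p,\tilde\cT)=(p,\cT)\). Hence
\begin{equation}\label{vir}
 \Big[\int A\cdot\tilde p\Big]_{t_0}^{t_1}=\int_{t_0}^{t_1}\!\!\int\big(A_t\cdot p+\mathsf A_1:\cT+\mathsf A_2:\cT\big).
\end{equation}
A cut-off at infinity is harmless here, by \eqref{crude} and the integrability of \(p\). By (A1) and \eqref{pP}, the left-hand side equals
\[
 \epsilon\sum_kc_k'\cdot\big(P_k(t_1)-P_k(t_0)\big)+O(\epsilon^{1/2}).
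\]
We split \([t_0,t_1]\) into intervals \(\mathcal I\subset[T,2T]\) with \(T=2^lt_0\), \(l\ge0\), and write \(\tau_*=\epsilon^2T=2^lT_0\). Double integrals below are over \(\R^2\times\mathcal I\).

\textbf{Step 1: The strictly monotone part.} Let
\[
 L=\tau_*^{5/8}/\epsilon=T^{1/2}\tau_*^{1/8}.
\]
By (A1) and (H3), Lemma \ref{equi} applies at this scale on the support of \(w\). Lemma \ref{low} gives
\[
 \cW(L,t)\le C\tau_*^{-\gamma},\qquad\gamma=\min\big\{\tfrac18,\tfrac58(\tfrac2q-1)\big\}.
\]
Let \(\phi\) be either \(w\) or \(\tr\mathsf A_1\). Integrating by parts and using (A2)--(A4), we find
\[
 \Big|\iint\phi\,(\partial_tF_0+\dv F+G)\Big|\le C\Big(\frac L{\epsilon T}+\sup_{\mathcal I}\cW\Big)\le C\tau_*^{-\gamma}.
\]
This includes the boundary terms in time, which are \(O(L/T)\). We estimate the cubic terms and \(A_t\cdot p\) by \eqref{weight}, noting that \(T\norm{\nabla w}_\infty\le C/\tau_*\). By (A2), \(\mathsf A_1:Q\ge w\abs{\nabla u}^2\). So \eqref{Tform} yields, with an absolute constant \(C_2\),
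\begin{align*}
 \iint(A_t\cdot p+\mathsf A_1:\cT)&\ge\iint w\abs{\nabla u}^2-C_2(\delta_0^{1/2}+\sigma)\iint we-C\tau_*^{-\gamma},\\
 \iint we&\le\iint w\abs{\nabla u}^2+C_2\delta_0^{1/2}\iint we+C\tau_*^{-\gamma}.
\end{align*}
We fix \(\delta_0\) and \(\sigma\) so that \(C_2(2\delta_0^{1/2}+\sigma)\le\frac12\). Then
\begin{equation}\label{slow}
 \iint(A_t\cdot p+\mathsf A_1:\cT)\ge\frac12\iint we-C\tau_*^{-\gamma}.
\end{equation}
The errors sum to \(O(T_0^{-\gamma})\).

\textbf{Step 2: The degenerate part.} The discs in (H3) lie in \(\{\abs x\le C\epsilon T\}\). So the energy in \(\{\abs x\ge\sigma T/4\}\) is at most \(\delta_0\).

There are \(O(\abs{\log\epsilon})\) intervals with \(T\le\epsilon^{-5}\). On each of them, (A5) and \eqref{crude} give \(\abs{\iint\mathsf A_2:\cT}\le C\epsilon^{1/2}\).

If \(T\ge\epsilon^{-5}\), then \(\epsilon T^{0.45}\ge T^{1/4}\), and Lemma \ref{low} gives
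\[
 \cW(T^{0.45},t)\le C\big(T^{-(2/q-1)/4}+T^{-3/80}\log T\big).
\]
By Proposition \ref{pos}, \(\iint\mathsf A_2:\cT\ge-C\epsilon^{1/2}T^{-\gamma'}\) for some \(\gamma'>0\). These bounds are summable. The total contribution of \(\mathsf A_2\) to \eqref{vir} is therefore at least \(-C\epsilon^{1/2}\abs{\log\epsilon}\). With \eqref{slow} and (A2), this proves the proposition.\qed

\section{Energy estimates near the dipoles}\label{sec:stat}

We return to the variables of \eqref{GP}, and use two known results. Let \(D\) be a disc, and suppose \(E_\epsilon(u_\epsilon;D)\le C\abs{\log\epsilon}\), where \(E_\epsilon(\cdot\,;D)\) is the energy in \(D\). By \cite{JSon}, along a subsequence \(Ju_\epsilon\) converges in \(\norm\cdot_D\) to a finite sum \(\pi\sum n_i\delta_{a_i}\) with \(n_i\in\mathbb Z\), and
\begin{equation}\label{F1}
 \liminf\abs{\log\epsilon}^{-1}E_\epsilon(u_\epsilon;D)\ge\pi\sum\abs{n_i}.
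\end{equation}
Moreover, if \(Ju_\epsilon\to\pm\pi\delta_a\) in \(\norm\cdot_{B(a,s)}\), then by \cite{CJ99,LX,AP}
\begin{equation}\label{F2}
 \liminf\big(E_\epsilon(u_\epsilon;B(a,s))-\pi\log(s/\epsilon)\big)\ge\gamma_0 .
\end{equation}

Let \(r_0=\frac1{32}\min_k\abs{\ell_k^\infty}\). Given points \(z_k\), we write
\[
 z_k^\pm=z_k\pm\tfrac12\ell_k^\infty,\qquad\mathcal A_k=\{\abs{x-z_k}\le\abs{\ell_k^\infty},\ \abs{x-z_k^\pm}\ge\tfrac1{16}\abs{\ell_k^\infty}\}.
\]

\begin{lemma}\label{stat}
Let \(0<r\le r_0\), let \(R\) be large, and let \(\epsilon\le\epsilon_0(R,r)\). Suppose that the discs \(B(z_k,8R)\) are disjoint, and that
\begin{gather}
 \norm{Ju-\pi(\delta_{z_k^+}-\delta_{z_k^-})}_{B(z_k,R)}\le r\quad\text{for all }k,\label{near}\\
 E_\epsilon(u)\le n(\pi\abs{\log\epsilon}+\gamma_0)+2\pi\sum_k\log\abs{\ell_k^\infty}+R^{-2}.\label{ener}
\end{gather}
Then there are points \(\xi_k^\pm\) with \(\abs{\xi_k^\pm-z_k^\pm}\le r/2\) such that
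\begin{equation}\label{flat}
 \norm{Ju-\pi(\delta_{\xi_k^+}-\delta_{\xi_k^-})}_{B(z_k,8R)}\le R^{-2}
\end{equation}
and
\begin{equation}\label{coer}
 2\pi\sum_k\log\frac{\abs{\ell_k}}{\abs{\ell_k^\infty}}+\Sigma+C^{-1}\sum_kY_k^2\le CR^{-2}.
\end{equation}
Here \(\ell_k=\xi_k^+-\xi_k^-\), \(\Sigma\) is the energy outside \(\bigcup_kB(z_k,R)\), and
\[
 Y_k=\int_{\mathcal A_k}\abs{Q(u)-2v_k\otimes v_k},\qquad v_k=\nabla^\perp\log\frac{\abs{x-\xi_k^+}}{\abs{x-\xi_k^-}} .
\]
The constant \(C\) depends only on the vectors \(\ell_k^\infty\).
\end{lemma}

\begin{proof}
It suffices to show that, for any sequence \(\epsilon\to0\) of maps satisfying the hypotheses, the conclusions hold eventually along a subsequence. We translate each disc to a fixed position, and pass to a limit of the Jacobians in each \(B(z_k,8R)\).

Test \eqref{near} with \((r/2-\abs{x-z_k^\pm})_+\). Since \(\pi/2>1\), the limit has a positive atom within \(r/2\) of \(z_k^+\), and a negative one within \(r/2\) of \(z_k^-\). By \eqref{F1} and \eqref{ener}, there are no other atoms and the degrees are \(\pm1\). This defines \(\xi_k^\pm\) and proves \eqref{flat}.

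By \eqref{F2}, each disc \(B(\xi_k^\pm,1/R)\) carries energy at least \(\pi\log\frac1{R\epsilon}+\gamma_0-o(1)\). So the energy is bounded on
\[
 \Omega_k=B(z_k,R)\setminus\big(\overline{B(\xi_k^+,1/R)}\cup\overline{B(\xi_k^-,1/R)}\big).
\]
Along a subsequence, \(u\) converges weakly in \(H^1(\Omega_k)\) to a map \(u_*\) with \(\abs{u_*}=1\). The convergence of the Jacobians shows that \(u_*\) has degree \(\pm1\) around \(\xi_k^\pm\). Hence \(\jj(u_*)=v_k+\nabla\phi\) with \(\phi\in H^1(\Omega_k)\).

An integration by parts gives
\[
 \frac12\int_{\Omega_k}\abs{v_k}^2=2\pi\log(R\abs{\ell_k})+O(R^{-2}).
\]
The field \(v_k\) is divergence free. Its normal component has mean zero on each boundary circle, and is \(O(1)\) on the small circles and \(O(R^{-2})\) on the large one. The trace and Poincar\'e inequalities on annuli then give
\[
 \Big|\int_{\Omega_k}v_k\cdot\nabla\phi\Big|\le CR^{-1}\norm{\nabla\phi}_{L^2(\Omega_k)} .
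\]
Consequently, with norms in \(L^2(\Omega_k)\),
\[
 E_\epsilon(u;\Omega_k)\ge2\pi\log(R\abs{\ell_k})-CR^{-2}+\tfrac14\norm{\nabla\phi}^2+\tfrac12\norm{\nabla(u-u_*)}^2-o(1).
\]
Add the contributions of the small discs and \(\Sigma\), and compare with \eqref{ener}. This gives \eqref{coer} with \(\norm{\nabla\phi}^2+\norm{\nabla(u-u_*)}^2\) in place of \(Y_k^2\). In particular these norms are bounded. Since \(Q(u_*)=2\jj(u_*)\otimes\jj(u_*)\), we have \(Y_k\le C(\norm{\nabla\phi}+\norm{\nabla(u-u_*)})\), and \eqref{coer} follows.
\end{proof}

\section{Proof of the main results}\label{sec:end}

We use the main theorem of \cite{BJS} in the case of total degree zero. It states that, for data well prepared with respect to \(\xi^0(0)\), for every disc \(D\) and every \(T\) before the first collision,
\begin{equation}\label{BJS}
 \sup_{0\le t\le T}\Big\|Ju_\epsilon(t)-\pi\sum_jd_j\delta_{\xi_j^0(t)}\Big\|_D\to0 .
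\end{equation}
(That paper also assumes a bound on the energy of large dyadic annuli, which follows here from \eqref{wp} and \eqref{F2}.)

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Fix \(\nu\) and \(\kappa\) as in Section \ref{sec:mono}. The remaining parameters are chosen in this order: \(r\le r_0\) small and fixed, \(R\) arbitrarily large, \(T_0\) large, and \(\epsilon\) small. The constants \(C\) below do not depend on the last three.

Let \(z_k^0\) be the midpoint of the \(k\)th dipole of \(\xi^0(T_0)\). By \eqref{asym}, we can arrange that \(\abs{z_k^0-c_kT_0}\le\kappa T_0\) and
\begin{equation}\label{T0}
 \abs{\ell_k^0(t)-\ell_k^\infty}+\abs{\dot\xi_k^{0,\pm}(t)-c_k}\le R^{-2}\qquad\text{for }t\ge T_0 .
\end{equation}
By \eqref{wp}, \eqref{asym} and the conservation of energy, \eqref{ener} holds at all times.

Call \(t_1>T_0\) \emph{admissible} if there are Lipschitz curves \(z_k\) on \([T_0,t_1]\), with \(z_k(T_0)=z_k^0\) and \(\abs{\dot z_k-c_k}\le\kappa\), such that \(u_\epsilon(t)\) satisfies \eqref{near} for all \(t\in[T_0,t_1]\). By \eqref{BJS} and \eqref{T0}, times close to \(T_0\) are admissible. Let \(t_1\) be admissible. Then \(\abs{z_k-c_kt}\le\kappa t\), so the discs \(B(z_k,8R)\) are disjoint. Lemma \ref{stat} provides \(\xi_k^\pm(t)\), \(\ell_k(t)\), \(\Sigma(t)\) and \(Y_k(t)\).

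\textbf{Step 1: The dipole vectors and the sound.} Since \(\abs{\ell_k-\ell_k^\infty}\le r\), \eqref{coer} gives \(\Sigma\le C(r+R^{-2})\le\delta_0\). By \eqref{loc} and \eqref{flat}, the rescaled solution \(u_\epsilon(\epsilon x,\epsilon^2t)\) satisfies (H1)--(H4), with \(C_0\) independent of \(R\). We take \(T_0\) so large and \(\epsilon\) so small that the error in Proposition \ref{mono} is at most \(R^{-2}\).

Put \(\Pi_k(t)=-2\pi(\ell_k(t)-\ell_k^\infty)^\perp\). By \eqref{flat}, the quantity \(\epsilon P_k\) at the rescaled time \(t/\epsilon^2\) equals \(-2\pi\ell_k(t)^\perp+O(R^{-2})\). By \eqref{BJS} and \eqref{T0}, \(\Pi_k(T_0)=O(R^{-2})\). Proposition \ref{mono} thus gives, for \(t\le t_1\) and \(\abs{c_k'-c_k}\le\kappa\),
\begin{equation}\label{mon2}
 \sum_kc_k'\cdot\Pi_k(t)\ge\frac12\int_{T_0}^t\int_{\mathcal O_\nu(s)\cap B(0,s/\nu)}e_\epsilon\,dx\,\frac{ds}s-CR^{-2}.
\end{equation}
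For fixed \(t\), choose \(c_k'=c_k-\kappa\Pi_k(t)/\abs{\Pi_k(t)}\), or \(c_k'=c_k\) if \(\Pi_k(t)=0\). Then
\[
 \sum_kc_k\cdot\Pi_k\ge\kappa\sum_k\abs{\Pi_k}-CR^{-2}.
\]
On the other hand, Taylor's formula gives
\[
 2\pi\log\frac{\abs{\ell_k}}{\abs{\ell_k^\infty}}=\frac12c_k\cdot\Pi_k+O(\abs{\Pi_k}^2),\qquad\abs{\Pi_k}\le2\pi r .
\]
We insert both relations in \eqref{coer}. For small \(r\) the quadratic terms are absorbed, and we obtain
\begin{equation}\label{key}
 \sum_k\abs{\ell_k(t)-\ell_k^\infty}+\Sigma(t)+\sum_kY_k(t)^2\le CR^{-2},\qquad T_0\le t\le t_1 .
\end{equation}

\textbf{Step 2: The velocities.} The momentum equation implies that, for \(f\in C_c^\infty\),
\begin{equation}\label{Jev}
 \frac d{dt}\int f\,Ju_\epsilon=-\frac12\int\nabla\nabla^\perp f:Q(u_\epsilon).
\end{equation}
Fix \(s\ge T_0\), and let \(f\) be a component of
\[
 \chi\big(8\abs{x-z_k^+(s)}/\abs{\ell_k^\infty}\big)\,\big(x-z_k^+(s)\big).
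\]
Let \(s\le t\le\min\{s+h,t_1\}\), where \(h=r_0/(\max_k\abs{c_k}+\kappa)\). Then \(f\) is affine near \(\xi_k^+(t)\) and vanishes near \(\xi_k^-(t)\). Moreover \(\nabla^2f\) is supported in the set \(\mathcal A_k\) of time \(t\).

The tensor \(v_k\otimes v_k-\frac12\abs{v_k}^2I\) is divergence free away from the vortices. Computing its flux through a small circle around \(\xi_k^+\), we get
\[
 -\int\nabla\nabla^\perp f:v_k\otimes v_k=\pi\nabla f(\xi_k^+)\cdot c(\ell_k).
\]
By \eqref{key}, the right-hand side of \eqref{Jev} therefore equals \(\pi\nabla f(\xi_k^+)\cdot c_k+O(R^{-1})\). We integrate from \(s\) to \(t\) and use \eqref{flat}, then add the results over successive steps of length \(h\). Together with \eqref{key}, this gives
\begin{equation}\label{vel}
 \abs{\xi_k^\pm(t)-\xi_k^\pm(s)-c_k(t-s)}\le CR^{-1}(1+\abs{t-s}),\qquad s,t\in[T_0,t_1].
\end{equation}

\textbf{Step 3: All times are admissible.} Let \(b_k=\frac12(\xi_k^++\xi_k^-)\). By \eqref{BJS} and \eqref{flat}, \(b_k(T_0)=z_k^0+O(R^{-2})\). Define a new curve \(\tilde z_k\) by affine interpolation between the value \(z_k^0\) at \(T_0\) and the values \(b_k(T_0+l)\) at the times \(T_0+l\le t_1\), \(l=1,2,\dots\). After the last node, continue it with velocity \(c_k\).

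By \eqref{vel}, \(\abs{\dot{\tilde z}_k-c_k}+\abs{\tilde z_k-b_k}\le C/R\) on \([T_0,t_1]\). By \eqref{flat} and \eqref{key}, the new curves satisfy \eqref{near} with \(r/2\) in place of \(r\), provided \(R\) is large. The map \(t\mapsto Ju_\epsilon(t)\in L^1\) is uniformly continuous on bounded intervals. So the supremum of the admissible times cannot be finite.

\textbf{Step 4: Conclusion.} For \(t\le T_0\), put \(\xi^\epsilon(t)=\xi^0(t)\). For \(t>T_0\), let \(\xi^\epsilon(t)\) consist of the points \(\xi_k^\pm(t)\) obtained with \(t_1=t\). By \eqref{BJS} and \eqref{flat}, the supremum in \eqref{T1} on discs of radius \(R\) is at most \(R^{-2}\) for small \(\epsilon\). By \eqref{T0}, \eqref{key} and \eqref{vel}, both suprema in \eqref{T2} are at most \(C/R\). For \(t>T_0\), the interaction energy of different dipoles is \(O(T_0^{-2})\). Hence \(\abs{H(\xi^\epsilon(t))-H(\xi^0(0))}\le CR^{-2}\), and the supremum in \eqref{T3} is at most \(CR^{-2}\). Letting \(R\to\infty\) slowly as \(\epsilon\to0\), we obtain Theorem \ref{thm1}.

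For Theorem \ref{thm2}, it suffices to consider small \(\nu\). For \(t\ge T_0\), the set \(\mathcal O_\nu(t)\) is disjoint from the discs \(B(z_k(t),R)\), so its energy is at most \(\Sigma(t)\le CR^{-2}\). By \eqref{mon2} with \(c_k'=c_k\) and by \eqref{key}, the double integral over \([T_0,\infty)\) is also at most \(CR^{-2}\). The quantity in Theorem \ref{thm2} is nonincreasing in \(T\), and \(R\) is arbitrary. The proof is complete.
\end{proof}

\end{document}
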